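\documentclass{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Kb}{\overline{\mathcal{K}}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Op}{\mathcal{O}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Embb}{\overline{\mathrm{Emb}}}
\newcommand{\Inj}{\mathrm{Inj}(\mathbb{R}^j,\mathbb{R}^n)}
\newcommand{\Gr}{\mathrm{Graph}_n}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Tot}{\mathrm{Tot}}
\DeclareMathOperator*{\holim}{holim}
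\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}
\title{On configuration space integrals for long embeddings\\ and the classes they detect}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Yoshioka constructed a cochain map from a model of the hairy graph complex to the de Rham complex of the space of long embeddings $\R^j\to\R^n$ modulo immersions, for $j\geq 3$, and for $j=2$ up to three loops. We construct such a map by configuration space integrals for all $j\geq1$, all $n-j\geq 2$ and any number of loops. When $n-j\geq3$, we prove that the integrals give the whole real cohomology of the unknot component. When $n-j=2$, they detect the same real homotopy classes as embedding calculus, and for $j\geq 2$ they are injective on the top graph cohomology with at least one loop. It follows that the space of long $2$-knots in $\R^4$ has infinite-dimensional rational homotopy in every positive degree.
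\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $\iota:\R^j\subset\R^n$ be the standard inclusion. We write $\K_{n,j}$ for the space of \textit{long embeddings}, that is, embeddings $\R^j\to\R^n$ equal to $\iota$ outside a ball. We write $\Kb_{n,j}$ for the homotopy fiber of its inclusion into the space of long immersions. Throughout, $j\geq1$ and $n-j\geq2$. Coefficients are real unless stated otherwise, and homotopy groups are based at $\iota$.

Graph complexes enter the study of these spaces in two ways. The first is \textit{embedding calculus} \cite{Wei,GW,GK}, which approximates $\Kb_{n,j}$ by a tower of spaces $T_l\Kb_{n,j}$. From this tower, Arone--Turchin \cite{AT} and Fresse--Turchin--Willwacher \cite{FTW} showed that for $n-j\geq3$ the rational homotopy of $\Kb_{n,j}$ is dual to the cohomology of the \textit{hairy graph complex} $HGC_{n,j}$.

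The second is \textit{configuration space integrals} \cite{BT,CCL,CR,Sak,SW}. They give explicit differential forms, also in codimension two, but the \textit{hidden faces} of configuration spaces may prevent them from giving a cochain map. Yoshioka \cite{Yos1} introduced graph complexes $DGC_{n,j}$ and $PGC'_{n,j}$, both quasi-isomorphic to $HGC_{n,j}$, and canceled the hidden faces by iterated integrals. He obtained a cochain map $DGC_{n,j}\to\Omega_{dR}(\Kb_{n,j})$ for $j\geq3$. For $j=2$ he obtained it on graphs of first Betti number $g\leq3$.

This leaves open both the remaining range and the question of what the integrals detect. Even for $j=1$ and $n\geq 4$, Voli\'c \cite{Vol2} poses it as an open problem whether the integration map is a quasi-isomorphism. For $j\geq2$, non-triviality was proved for classes with at most one loop in \cite{Sak,SW}, and for uni-trivalent classes with two or three loops in \cite{Yos2,Yos3}. Recently Irikura \cite{Iri} obtained further infinite-dimensionality results in codimension two, using hairy graphs and $DGC_{n,j}$.

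\bigskip

Our first result removes the restriction on $j$ and $g$.

\begin{theorem}[Theorem \ref{hairy}]\label{A}
For all $j\geq1$ and $n-j\geq2$, configuration space integrals define a cochain map
\[
I:HGC_{n,j}\longrightarrow\Omega_{dR}(\Kb_{n,j}).
\]
If $j\geq2$, its composite with $PGC'_{n,j}\to HGC_{n,j}$ is homotopic to a cochain map that sends each graph without internal black vertices to its own configuration space integral, with no correction term.
\end{theorem}

Since we work over a field, $DGC_{n,j}$ may equally be taken as the source. Our modification of the integrals differs from Yoshioka's. We twist the Gauss map by a framing of $\R^n$ adapted to the embedding, so that no decorations are needed. We do not compare the two maps.

Integration over spheres gives maps
\[
I_*:\pi_m(\Kb_{n,j})\otimes\R\longrightarrow H^m(HGC_{n,j})^\vee\qquad(m\geq1).
\]
We write $S(-)$ for the free graded commutative algebra and $(\Kb_{n,j})_\iota$ for the component of $\iota$.

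\begin{theorem}[Section \ref{calculus}]\label{B}
\begin{itemize}
\item[(1)] If $n-j\geq3$, then $I_*$ is an isomorphism for every $m\geq1$, and $I$ induces an isomorphism of algebras
\[
S\bigl(H^{>0}(HGC_{n,j})\bigr)\xrightarrow{\ \cong\ }H^*\bigl((\Kb_{n,j})_\iota;\R\bigr).
\]
If moreover $n\geq2j+2$, then $S(HGC_{n,j})\to\Omega_{dR}(\Kb_{n,j})$ is a quasi-isomorphism.
\item[(2)] For every $n-j\geq2$, the kernel of $I_*$ consists exactly of the elements that vanish in $\pi_m(T_l\Kb_{n,j})\otimes\R$ for all $l$.
\end{itemize}
\end{theorem}

The abstract isomorphism in (1) is known by \cite{AT,FTW}. What is new is that integrals realize it, and our proof does not use those computations. For $j=1$, part (1) answers the counterpart of Voli\'c's question for $\Kb_{n,1}$.

In codimension two the tower does not give the rational homotopy type of the space of embeddings (see \cite{LM}), so homotopy classes have to be constructed by hand. Let $H^{top}(HGC_{n,j}(g))$ be the space of cocycles made of uni-trivalent graphs with $g$ loops. For $n=j+2$ it lies in degree $(g-1)(j-1)$.

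\begin{theorem}[Subsection \ref{proofC}]\label{Cthm}
Let $j\geq2$ and $g\geq1$. For each non-zero $w\in H^{top}(HGC_{j+2,j}(g))$, the form $I(w)$ is non-zero on some element of $\pi_{(g-1)(j-1)}(\Kb_{j+2,j})$.
\end{theorem}

\begin{cor}[Subsection \ref{lower}]\label{D}
For all $j\geq2$ and $g\geq2$, the vector space $\pi_{(g-1)(j-1)}(\K_{j+2,j})\otimes\Q$ is infinite-dimensional. In particular,
\[
\pi_m(\K_{4,2})\otimes\Q\quad\text{and}\quad\pi_{m-1}\bigl(\mathrm{Diff}_\partial(S^1\times D^3)\bigr)\otimes\Q
\]
are infinite-dimensional for every $m\geq1$.
\end{cor}

The case $g=2$ of the corollary is due to Budney--Gabai and Watanabe \cite{BG,Wat}, and the case $g=3$ to Yoshioka \cite{Yos3}. For $j\geq3$ these last two results may overlap with \cite{Iri}, and we claim no priority there. For $j=2$ and $g\geq4$, the cochain map of \cite{Yos1} is not available.

The natural completion of Theorem \ref{Cthm} would be that $I$ is injective on all graph cohomology of non-negative degree in codimension two. We neither prove nor disprove this.

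Several ideas come from earlier work. Propagators adapted to a framing go back to Kontsevich \cite{Kon1}, and Leturcq \cite{Let} used them for high-dimensional knots. Degree counts like that of Lemma \ref{linear} appear in the study of relative formality \cite{LV,TW}. Voli\'c \cite{Vol1} first extended Bott--Taubes integrals to the Taylor tower. Section \ref{top} uses the ribbon families and planetary systems of \cite{SW,Yos2,Yos3}, iterated Samelson products in the spirit of \cite{Kos}, and the STU relation and surface weight systems of \cite{Bar}.

\bigskip

Section \ref{prelim} fixes notation and proves a vanishing lemma. In Section \ref{localized}, we define a graph complex $\G(U)$ for open subsets $U\subset\R^j$ and compare $\G(\R^j)$ with $HGC_{n,j}$. In Section \ref{integrals}, we define the integrals naturally in $U$ and prove Theorem \ref{A}. This naturality is the main tool for Theorem \ref{B}, proved in Section \ref{calculus}, and for Theorem \ref{Cthm}, proved in Section \ref{top}.

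\section{Preliminaries for the localized graph complex}\label{prelim}

\subsection{The space of long embeddings}

We regard spaces of maps as simplicial sets of smooth families. An element of $\Omega_{dR}(X)$ is a compatible choice of a smooth form on each simplex of $X$.

\begin{definition}
Let $\Op$ be the poset of open subsets of $\R^j$ that contain $\{|x|\geq1\}$. A \textit{domain} is a closed codimension zero submanifold $K\subset\R^j$ whose interior $\mathring K$ is in $\Op$. Let $\Emb(K)$ be the space of embeddings $\psi:K\to\R^n$ that agree with $\iota$ near $\{|x|\geq1\}$ and send $K\cap\mathring D^j$ into $\mathring D^n$. Let $\Embb(K)$ be the homotopy fiber of the derivative
\[
\Emb(K)\longrightarrow\Map_\partial(K,\Inj)
\]
at the constant map $\iota$. Here $\Inj$ is the space of linear injections, and $\Map_\partial$ denotes maps equal to $\iota$ near $\{|x|\geq 1\}$. We define $\Embb(U)$ for $U\in\Op$ in the same way.
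\end{definition}

By Smale--Hirsch theory, $\Embb(\R^j)\simeq\Kb_{n,j}$.

\begin{definition}
Let $\mathcal T$ be the space of smooth maps $\tau:\R^n\times[0,\infty)\to GL_n(\R)$ that equal $1$ outside a compact subset of $\mathring D^n\times[0,1)$. Put
\[
\E(K)=\{(\psi,\tau)\in\Emb(K)\times\mathcal T\mid\tau(\psi(x),0)\,d\psi_x=\iota\text{ for all }x\in K\},
\]
with base point $(\iota,1)$.
\end{definition}

\begin{lemma}\label{model}
The paths $r\mapsto\tau(\psi(x),r)\,d\psi_x$ define a weak equivalence $\E(K)\to\Embb(K)$, natural in $K$.
\end{lemma}

\begin{proof}
The space $\mathcal T$ is contracted by $\tau(y,r+t)$, $0\leq t\leq1$. This contraction is a homotopy from the map
\[
q:\Emb(K)\times\mathcal T\to\Map_\partial(K,\Inj),\qquad q(\psi,\tau)(x)=\tau(\psi(x),0)\,d\psi_x,
\]
to the derivative of $\psi$. The map $q$ is a fibration. Indeed, a homotopy of maps to $\Inj$ lifts to a homotopy of maps $K\to GL_n(\R)$ starting at $1$. This extends from $\psi(K)\times0$ to $\R^n\times[0,\infty)$ by means of a tubular neighborhood and a cut-off in the time variable, and we multiply $\tau$ by the extension. So the fiber $\E(K)$ of $q$ is the homotopy fiber of the derivative.
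\end{proof}

From now on we use $\E(\R^j)$ as our model of $\Kb_{n,j}$.

\subsection{Configuration spaces and graphs}

\begin{notation}
For a finite set $A$, let $C_A(\R^d)$ be the configuration space. Let $C_A[\R^d]$ be its compactification as a manifold with corners, in which points may collide or escape to infinity. Let $F_d(A)$ be the compactification of $C_A(\R^d)$ modulo translations and rescalings. The codimension one faces of $C_A[\R^d]$ correspond to subsets $S\subset A$. They are
\[
C_{A/S}[\R^d]\times F_d(S)\quad(|S|\geq2),\qquad C_{A\setminus S}[\R^d]\times F_d(S\sqcup\{*\})\quad(S\neq\emptyset).
\]
On a face of the second kind, called \textit{infinite}, the points of $S$ escape to infinity and $*$ stands for all the other points.
\end{notation}

\begin{definition}[Graphs]
A \textit{graph on $A$} has $A$ as its set of black vertices, and has unlabeled white vertices of valence at least three. Loop edges and multiple edges are allowed, and each component contains a black vertex. Edges have degree $n-1$ and white vertices have degree $-n$. An orientation is an ordering of these, subject to the Koszul rule, together with directions of the edges. Reversing an edge gives the sign $(-1)^n$.

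Oriented graphs span a commutative dg algebra (cdga) $\Gr(A)$. Its product is superposition. Its differential $d$ contracts the edges that have a white end and are not loop edges. The \textit{order} of a graph is the number of edges minus the number of white vertices.
\end{definition}

The edges here are the dashed edges of \cite{Yos1}. We use the following theorem of Kontsevich. See \cite[Theorem 8.1]{LV}, and \cite{AT}, \cite[Section 1.4]{Yos1} for the version with loop edges and multiple edges.

\begin{theorem}\label{graphs}
There is a quasi-isomorphism of cdgas $\Gr(A)\to H^*(C_A(\R^n))$. It sends the edge $ab$ to the class of the Gauss form $\omega_{ab}$, and graphs with white vertices or loop edges to zero.
\end{theorem}

Let $N\Gr(A)$ be the subcomplex spanned by graphs without isolated black vertices. Let $M\Gr(A)$ be the span of the \textit{hairy} graphs, those whose black vertices are univalent. A surjection $f:A\to B$ induces a cochain map $f_*:N\Gr(A)\to N\Gr(B)$ by identifying black vertices. Cutting graphs open at their black vertices gives an isomorphism of graded spaces
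\begin{equation}\label{free}
N\Gr(A)=\bigoplus_s\bigl(\R[\mathrm{Surj}(s,A)]\otimes M\Gr(s)\bigr)_{\Sigma_s}.
\end{equation}

A connected hairy graph with $s$ hairs and first Betti number $g$ has order $s+g-1$. This is at least $s/2$, with equality only for a single edge, which we call a \textit{chord}. So a graph of order $k$ in $N\Gr(A)$ has at most $2k$ black vertices, with equality only for $k$ disjoint chords. By the valence condition, it also has at most $2k$ white vertices.

\begin{definition}
The \textit{hairy graph complex} $HGC_{n,j}$ is spanned by connected hairy graphs with unlabeled black vertices of degree $-j$. Its differential contracts the edges between distinct white vertices. A graph of order $k$ with $g$ loops has degree
\begin{equation}\label{degree}
k(n-j-2)+(g-1)(j-1)+\sum_{v\text{ white}}(\mathrm{val}(v)-3).
\end{equation}
\end{definition}

\subsection{Two vanishing lemmas}

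In this subsection, graphs have no loop edges and satisfy no condition on valences or components. We write $\omega_\gamma$ for the product, over the edges of $\gamma$, of the pullbacks of the unit volume form of the sphere by the direction maps.

\begin{lemma}[Kontsevich \cite{Kon1,Kon2}; see {\cite[Chapter 9]{LV}}]\label{kontsevich}
Let $d\geq2$ and let $\gamma$ have vertex set $S$, with $|S|\geq2$. Then $\int_{F_d(S)}\omega_\gamma=0$, unless $\gamma$ is a single edge with its two ends. In that case the integral is $\pm1$.
\end{lemma}

\begin{lemma}\label{linear}
Let $\gamma$ have a non-empty set $B$ of black vertices, placed on $\iota(\R^j)$, and white vertices placed in $\R^n$. Let $\theta_\gamma$ be the form on $C_B(\R^j)$ obtained by integrating $\omega_\gamma$ over the white vertices. If $\gamma$ has an edge or a white vertex, then $\theta_\gamma=0$.
\end{lemma}

\begin{proof}
Suppose that a white vertex has valence at most one, or that a component has no black vertex. Then a non-zero vector field along the fiber annihilates $\omega_\gamma$, so $\theta_\gamma=0$. If a white vertex $y$ is bivalent with distinct neighbors $y_1,y_2$, then Kontsevich's involution $y\mapsto y_1+y_2-y$ reverses the sign of the integral. If its two neighbors coincide, then $\omega_\gamma=0$.

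In the remaining case, cut $\gamma$ open at its black vertices. By Fubini's theorem, $\theta_\gamma$ is the product of the forms of the resulting components. Take a component with $e\geq1$ edges, $w$ white vertices and $h$ hairs, attached to $b\leq h$ black vertices of $\gamma$. We have $e-w\geq h-1$ by connectedness and $2e-3w\geq h$ by the valence condition. So its form has degree
\[
(n-1)e-nw=(n-3)(e-w)+(2e-3w)\geq(n-2)(h-1)+1>j(b-1).
\]
But this form is pulled back from the quotient of $C_b(\R^j)$ by translations, which has dimension $j(b-1)$. Hence it is zero.
\end{proof}

The point of Lemma \ref{linear} is that the form vanishes before the black vertices are integrated. So it does not matter which form in the black vertices we multiply it by.

\section{The localized graph complex}\label{localized}

\subsection{Currents on diagonals}

The space $C_1[\R^j]$ is a closed disk. For $U\in\Op$, put $\bar U=U\cup\partial C_1[\R^j]$, and let $C_A[U]\subset C_A[\R^j]$ be the preimage of $\bar U^A$. Let $\Omega_U(A)$ be the space of smooth forms on $C_A[U]$ with compact support. We regard $\alpha\in\Omega_U(A)$ as the current $\beta\mapsto\int\alpha\wedge\beta$ on $(\R^j)^A$, of degree $|\alpha|-j|A|$. Permutations of $A$ act by pushing currents forward.

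\begin{definition}
For a surjection $f:A\to P$, let $f^*$ be the push-forward of currents along the diagonal $(\R^j)^P\to(\R^j)^A$. Put
\[
\C_U(A)=\bigoplus_{f:A\to P}f^*\Omega_U(P),
\]
where the sum runs over the partitions of $A$.
\end{definition}

The sum is direct because the summands are mutually singular. By Stokes' theorem, the boundary of the current $\alpha\in\Omega_U(A)$ is
\begin{equation}\label{boundary}
\partial\alpha=\pm d\alpha+\sum_{S\subset A,\ |S|\geq2}\pm f_S^*\,\partial_S\alpha,\qquad\partial_S\alpha=\int_{F_j(S)}\alpha\in\Omega_U(A/S),
\end{equation}
where $f_S:A\to A/S$ is the projection. Thus $\C_U(A)$ is a subcomplex of the complex of currents. The cross product of currents maps $\C_U(A)\otimes\C_U(B)$ to $\C_U(A\sqcup B)$, because the maps that forget points are smooth.

\begin{lemma}\label{currents}
The cross product $\Omega_U(1)^{\otimes A}\to\C_U(A)$ is a quasi-isomorphism. Moreover, $H^{-i}(\Omega_U(1))=H_i(\bar U,\partial C_1[\R^j])$.
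\end{lemma}

\begin{proof}
The second claim is Poincar\'e duality. For the first, let $X=C_1[\R^j]^A$, with interior $Y=(\R^j)^A$. Let $u_P:C_P(\R^j)\to X$ be the strata of $Y$. Push the sheaves of forms on the spaces $C_P[\R^j]$ forward to $X$. Formula \eqref{boundary} makes their sum a complex $\mathscr C$ of fine sheaves, and $\C_U(A)=\Gamma_c(\bar U^A,\mathscr C)$. By the K\"unneth theorem, it suffices to show that $\Omega_X[j|A|]\to\mathscr C$ is a quasi-isomorphism of sheaves.

Filter $\mathscr C$ by $|P|$. A manifold with corners is locally homotopy equivalent to its interior, so the graded pieces are sums of the complexes $Ru_{P*}\R[j|P|]$. Hence both sides are derived direct images from $Y$, and we may work on $Y$.

There $\mathscr C$ is a subcomplex of the complex $\mathscr D$ of all currents, and $\Omega_Y[j|A|]\to\mathscr D$ is a quasi-isomorphism. It remains to show that $\mathscr C\to\mathscr D$ is one. This can be tested by applying $u_P^!$ for each $P$. Since $u_P^!Ru_{P'*}=0$ for $P'\neq P$, the complex $u_P^!\mathscr C$ is the shifted de Rham complex of the stratum. Its map to $u_P^!\mathscr D$ sends $1$ to the current of integration over the stratum, so it is the Thom isomorphism.
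\end{proof}

\subsection{The localized graph complex $\G(U)$}

\begin{definition}
For $U\in\Op$, put
\[
\G(U)=\Bigl(\bigoplus_A\C_U(A)\otimes N\Gr(A)\Bigr)\Big/\bigl(f^*c\otimes\Gamma\sim c\otimes f_*\Gamma\bigr),
\]
where $f$ runs over surjections of finite sets, including bijections. Its differential is $D=\partial\otimes1+1\otimes d$. Its product is given by the cross product of currents and the disjoint union of graphs. All signs follow the Koszul rule.
\end{definition}

This is a cdga, covariant in $U$. It is graded by the order, $\G=\bigoplus_{k\geq0}\G_k$, and it is augmented by the projection to $\G_0=\R$. As a graded space,
\[
\G(U)=\bigoplus_{i\geq0}\bigl(\Omega_U(i)\otimes N\Gr(i)\bigr)_{\Sigma_i}.
\]
In this description the differential is
\begin{equation}\label{diff}
D(\alpha\otimes\Gamma)=\pm d\alpha\otimes\Gamma\pm\alpha\otimes d\Gamma+\sum_S\pm\,\partial_S\alpha\otimes(f_S)_*\Gamma.
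\end{equation}
The form $\alpha$ takes the place of the solid edges of \cite{Yos1}.

Filter $\G(U)$ by the number of white vertices. This filtration is finite in each order. By \eqref{free} and Lemma \ref{currents}, there is a natural quasi-isomorphism
\begin{equation}\label{gr}
\bigoplus_s\bigl(\Omega_U(1)^{\otimes s}\otimes M\Gr(s)\bigr)_{\Sigma_s}\xrightarrow{\ \simeq\ }\bigoplus_s\bigl(\C_U(s)\otimes M\Gr(s)\bigr)_{\Sigma_s}=\mathrm{gr}\,\G(U),
\end{equation}
where $M\Gr(s)$ has the zero differential.

\subsection{Relationship between $\G(U)$, $HGC_{n,j}$ and $\Gr$}

Fix a compactly supported $j$-form $\mu$ on $\R^j$ of integral one. Define $\epsilon:\G(\R^j)\to S(HGC_{n,j})$ as follows. If $\Gamma$ is hairy with $s$ hairs and $\alpha$ is a function, put $\epsilon(\alpha\otimes\Gamma)=(\int\alpha\,\mu^{\times s})\,\Gamma$. In all other cases put $\epsilon(\alpha\otimes\Gamma)=0$.

\begin{prop}\label{epsilon}
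The map $\epsilon$ is a surjective quasi-isomorphism of cdgas and preserves the order.
\end{prop}

\begin{proof}
It is multiplicative by Fubini's theorem. It kills the first and the last terms of \eqref{diff}, and the terms of $d\Gamma$ that are not hairy. So it is a cochain map. It is surjective because $\epsilon(1\otimes\Gamma)=\Gamma$ for hairy $\Gamma$. Finally, $H^*(\Omega_{\R^j}(1))$ is spanned by the constant function, in degree $-j$. By \eqref{gr}, $\epsilon$ is a quasi-isomorphism on the associated graded complexes.
\end{proof}

Let $\Op_l\subset\Op$ consist of the disjoint unions of a tubular neighborhood of $\{|x|\geq1\}$ and at most $l$ open balls.

\begin{prop}\label{balls}
If $U\in\Op_l$ has exactly $r$ balls $U_1,\dots,U_r$, there is a quasi-isomorphism of cdgas $\G(U)\to\Gr(r)$. It sends the chord $\chi_{ab}$, whose two ends carry unit bump forms on $U_a$ and $U_b$, to the edge $ab$.
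\end{prop}

\begin{proof}
A current $c\in\C_U(A)$ of degree zero is a signed measure. Send $c\otimes\Gamma$ to
\[
\sum_{f:A\to\{1,\dots,r\}}c\Bigl(\prod_{a\in A}U_{f(a)}\Bigr)\,f_*\Gamma,
\]
and send the terms with currents of other degrees to zero. This is a map of cdgas. We have $H^*(\Omega_U(1))=\R^r$ in degree zero. So the cohomology of the left side of \eqref{gr} is spanned by hairy graphs whose hairs are labeled by $1,\dots,r$. Our map identifies these with the graphs on $\{1,\dots,r\}$.
\end{proof}

Following \cite{Wei}, we call a contravariant functor from $\Op$ to spaces \textit{good} if it sends isotopy equivalences to weak equivalences and increasing unions to homotopy limits. It has \textit{degree $\leq l$} if the following holds. For any $U$ and any pairwise disjoint closed subsets $A_0,\dots,A_l$ of $U$ lying in $\mathring D^j$, its values on the sets $U\setminus\bigcup_{i\in S}A_i$ form a homotopy cartesian cube. For covariant functors to complexes or cdgas we use the dual definitions.

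\begin{prop}\label{poly}
The functor $\G$ is good. If $k_1+\dots+k_p=k$, then the functor $\G_{k_1}\otimes\dots\otimes\G_{k_p}$ to complexes has degree $\leq2k$.
\end{prop}

\begin{proof}
Compactness of supports gives the condition on unions. Isotopy invariance follows from \eqref{gr} and Lemma \ref{currents}. By \eqref{gr}, the tensor product is built by finitely many extensions from shifted direct summands of the functors $\Omega_U(1)^{\otimes s}\simeq\Omega_c(\bar U^s)$ with $s\leq2k$. Given more than $s$ disjoint closed sets $A_i$, the open sets $(\bar U\setminus A_i)^s$ cover $\bar U^s$. The Mayer--Vietoris sequence now shows that $\Omega_c(\bar U^s)$ has degree $\leq 2k$.
\end{proof}

\section{The configuration space integrals}\label{integrals}

\subsection{The integrals $I:\G(\mathring K)\to\Omega_{dR}(\E(K))$}

\begin{definition}
For $\tau\in\mathcal T$, the \textit{twisted Gauss map} $G_\tau:C_2(\R^n)\to S^{n-1}$ sends $(y,z)$ to the direction of
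\[
\tau\Bigl(\frac{y+z}2,\,|z-y|\Bigr)(z-y).
\]
\end{definition}

We have $G_\tau(z,y)=-G_\tau(y,z)$. The map $G_\tau$ is the ordinary Gauss map when $|y|$ or $|z|$ exceeds $2$, and it extends smoothly to $C_2[\R^n]$.

Let $(\psi,\tau)$ be a simplex of $\E(K)$. Let $\Gamma\in N\Gr(A)$ be a graph with set $T$ of white vertices. The fiber product
\[
C_{A,T}(\psi)=C_A[\mathring K]\times_{C_A[\R^n]}C_{A\sqcup T}[\R^n]
\]
is the compactified configuration space of Bott and Taubes \cite{BT}; see also \cite{CR,Let}. It is a manifold with corners, proper over $C_A[\mathring K]$, and it varies smoothly with $\psi$. Its codimension one faces correspond to the subsets of $A\sqcup T$ that collapse or escape to infinity.

\begin{definition}
For $\alpha\in\Omega_{\mathring K}(A)$, define a form on the simplex by the fiber integral
\[
I(\alpha\otimes\Gamma)=\int_{C_{A,T}(\psi)}\alpha\wedge\bigwedge_{e=(v,w)}G_\tau(y_v,y_w)^*\mathrm{vol}_{S^{n-1}},
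\]
where $e$ runs over the edges and $y_v\in\R^n$ is the position of $v$. If $\Gamma$ has a loop edge, put $I(\alpha\otimes\Gamma)=0$.
\end{definition}

The signs are those obtained by first integrating out the white vertices as in \cite{LV}, and then applying the current $\alpha$. With this convention, the signs in \eqref{diff} are the boundary orientations of the corresponding faces.

\begin{theorem}\label{stokes}
The map $I:\G(\mathring K)\to\Omega_{dR}(\E(K))$ is a map of augmented cdgas, natural in the domain $K$.
\end{theorem}

\begin{proof}
Naturality is clear, and multiplicativity is Fubini's theorem. At the base point, $I$ vanishes in positive order by Lemma \ref{linear}. Graphs with a loop edge span a subcomplex, on which $I$ vanishes. So let $\Gamma$ have no loop edge. By Stokes' theorem, $dI(\alpha\otimes\Gamma)$ is the sum of $\pm I(d\alpha\otimes\Gamma)$ and the integrals over the faces.

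First let a set $S\subset A\sqcup T$ collapse to a point $y\in\R^n$. Let $\Gamma_S$ be the subgraph on $S$. We describe the infinitesimal configuration $(z_v)_{v\in S}$ by the coordinates $\tau(y,0)z_v$. This change of coordinates preserves the orientation. In the new coordinates, the edges of $\Gamma_S$ carry the ordinary Gauss forms. If $S$ has black vertices and $y=\psi(x)$, then $\tau(y,0)d\psi_x=\iota$, so these vertices lie on $\iota(\R^j)$ in their original coordinates. The edges outside $\Gamma_S$ do not depend on the $z_v$.

\begin{itemize}
\item[(1)] Suppose that $S$ has at most one black vertex. The infinitesimal configurations form $F_n(S)$, and $\alpha$ does not depend on them. By Lemma \ref{kontsevich}, the face contributes only when $\Gamma_S$ is a single edge. These faces give $\pm I(\alpha\otimes d\Gamma)$. (Contracting one of several parallel edges creates a loop edge, so that term is zero on both sides.)

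\item[(2)] Suppose that $S$ has at least two black vertices. The form $\alpha$ does not depend on the white vertices of $S$, so we integrate these first. By Lemma \ref{linear}, the result is zero unless $S\subset A$ and $\Gamma_S$ has no edge. In that case the face gives $\pm I(\partial_S\alpha\otimes(f_S)_*\Gamma)$. If $S\subset A$ and $\Gamma_S$ has an edge, this term is zero too, since $(f_S)_*\Gamma$ has a loop edge.
\end{itemize}

Next let $S$ escape to infinity. The edges with an end in $S$ carry ordinary Gauss forms. They form a graph $\gamma$ on $S\sqcup\{*\}$, where $*$ is a black vertex at the origin, and every vertex of $S$ has the same valence in $\gamma$ as in $\Gamma$.

\begin{itemize}
\item[(3)] Suppose that $S$ has a black vertex. This vertex has an edge. Integrating the white vertices of $S$ first gives zero by Lemma \ref{linear}.

\item[(4)] Suppose that $S$ has only white vertices. Then the integral has the factor $\int_{F_n(S\sqcup\{*\})}\omega_\gamma$. This is zero by Lemma \ref{kontsevich}, since $\gamma$ has at least three edges.
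\end{itemize}

Comparing with \eqref{diff}, we obtain $dI=ID$.
\end{proof}

\subsection{The integrals of hairy graphs and plain graphs}

For $j\geq2$, the complex $PGC'_{n,j}$ of \cite{Yos1} is spanned by connected graphs that may also have solid edges between black vertices, and internal black vertices, which meet only solid edges. Its differential contracts edges, with the signs given by Stokes' theorem. The projection $PGC'_{n,j}\to HGC_{n,j}$ is a quasi-isomorphism \cite{Yos1}.

Let $PGC'_0$ be the subcomplex of graphs without internal black vertices. Such a graph is a pair $(\gamma,\Gamma)$ of a solid graph $\gamma$ and a dashed graph $\Gamma$ on the same black vertices. Its \textit{configuration space integral} is $I(\omega_\gamma\otimes\Gamma)$. Here $\omega_\gamma$ is the product of the Gauss forms in $\R^j$, and is taken to be zero if $\gamma$ has a loop edge.

\begin{theorem}[Theorem \ref{A}]\label{hairy}
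There is an order-preserving cochain map $\sigma:HGC_{n,j}\to\G(\R^j)$, unique up to homotopy, such that $\epsilon\sigma$ is the inclusion. Hence $I\sigma:HGC_{n,j}\to\Omega_{dR}(\Kb_{n,j})$ is a cochain map.

If $j\geq2$, the configuration space integrals on $PGC'_0$ extend to a cochain map on $PGC'_{n,j}$, which is homotopic to the composite of $I\sigma$ with the projection.
\end{theorem}

\begin{proof}
Over a field, a surjective quasi-isomorphism has the right lifting property with respect to injective cochain maps, and the lifts are unique up to homotopy. Applied to $\epsilon$, this gives $\sigma$.

Let $j\geq 2$. We have $\partial_S\omega_\gamma=\pm\omega_{\gamma/S}\int_{F_j(S)}\omega_{\gamma_S}$. By Lemma \ref{kontsevich}, the last terms of \eqref{diff} therefore reduce to contractions of solid edges. So $(\gamma,\Gamma)\mapsto\omega_\gamma\otimes\Gamma$ is a cochain map $PGC'_0\to\G(\R^j)$. Its composite with $\epsilon$ is the projection to $HGC_{n,j}$, since solid edges have positive degree. By the lifting property it extends to a lift of the projection on $PGC'_{n,j}$. We compose this lift with $I$.
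\end{proof}

We write $I$ also for $I\sigma$. By Proposition \ref{epsilon}, $\sigma$ extends to a quasi-isomorphism of cdgas $S(HGC_{n,j})\to\G(\R^j)$.

\section{Relationship between the integrals and embedding calculus}\label{calculus}

\subsection{Real models near a base point}

In this section cdgas may be unbounded. They have an additional grading by order $k\geq0$, with $\R$ in order zero. For such an algebra $R$, let $\langle R\rangle$ be the derived space of cdga maps $R\to\R$, based at the augmentation. Let $QR$ be the complex of derived indecomposables, which is computed by the Harrison complex of the augmentation ideal. We use the following standard facts \cite{Sul,Ber}.

\begin{itemize}
\item[(a)] A map $R\to\Omega_{dR}(X)$ determines a map $X\to\langle R\rangle$. The functor $\langle-\rangle$ sends homotopy colimits to homotopy limits, and $Q$ preserves homotopy colimits.
\item[(b)] For $m\geq1$ there is a natural identification $\pi_m\langle R\rangle=H^m(QR)^\vee$. For $m=1$ the right side is a pronilpotent Lie algebra, with the Campbell--Hausdorff product. For a homotopy pushout of cdgas, the exact sequence of homotopy groups is dual to the Mayer--Vietoris sequence of $Q$.
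\item[(c)] If $X$ is simply connected of finite type and $R\to\Omega_{dR}(X)$ is a quasi-isomorphism of augmented cdgas, then $\pi_m(X)\otimes\R\cong\pi_m\langle R\rangle$ for all $m\geq 1$.
\end{itemize}

For a finitely generated nilpotent group $\pi$, we write $\pi\otimes\R$ for its real Malcev completion. Any homomorphism from $\pi$ to a real prounipotent group extends uniquely to $\pi\otimes\R$.

\begin{definition}
A based map $X\to\langle R\rangle$ is a \textit{local model} if the base component of $X$ is nilpotent with finitely generated homotopy groups, and $\pi_m(X)\otimes\R\to\pi_m\langle R\rangle$ is an isomorphism for all $m\geq1$.
\end{definition}

\begin{lemma}\label{pullback}
Let $X_i\to\langle R_i\rangle$ $(i=0,1,2)$ be local models, compatible with diagrams $X_1\to X_0\leftarrow X_2$ and $R_1\leftarrow R_0\to R_2$. Let $X$ be the homotopy pullback and $R$ the homotopy pushout. Then $X\to\langle R\rangle$ is a local model.
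\end{lemma}

\begin{proof}
The components of a homotopy pullback of nilpotent spaces are nilpotent \cite[Chapter 4]{MP}. For $m\geq1$ we have the exact sequence
\[
\pi_{m+1}X_1\times\pi_{m+1}X_2\to\pi_{m+1}X_0\to\pi_mX\to\pi_mX_1\times_{\pi_mX_0}\pi_mX_2\to1.
\]
In particular $\pi_mX$ is finitely generated. There is a similar sequence for $\langle R\rangle$. On finitely generated nilpotent groups, the functor $-\otimes\R$ is exact and preserves fiber products (see \cite[Chapter 5]{MP} for rationalization, and then extend scalars in the Lie algebras). The five lemma finishes the proof.
\end{proof}

\subsection{The integrals on the Taylor tower}

For a good functor $F$, put $T_lF(U)=\holim F(V)$, taken over the $V\in\Op_l$ with $V\subset U$. We use the following results.

\begin{itemize}
\item[(W1)] The functor $T_lF$ is good and has degree $\leq l$ \cite[Theorem 6.1 and Section 10]{Wei}.
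\item[(W2)] If $F$ has degree $\leq l$, then $F\to T_lF$ is an equivalence \cite[Theorem 5.1]{Wei}.
\item[(W3)] If $n-j\geq3$, then $\Embb(\R^j)\to T_l\Embb(\R^j)$ is $(l(n-j-2)-j+1)$-connected \cite{GK,GW}.
\end{itemize}

The duals of (W1) and (W2) hold for functors to cdgas or complexes. To see this, apply them to the spaces of maps into an arbitrary fixed object.

Put $F(U)=\holim_{K\subset U}\E(K)$, over the domains $K$ in $U$. By Lemma \ref{model}, $F\simeq\Embb$, and we put $T_l\Kb_{n,j}=T_lF(\R^j)$. Since $\G(U)$ is the filtered colimit of the algebras $\G(\mathring K)$, Theorem \ref{stokes} gives a natural based map $F(U)\to\langle\G(U)\rangle$. Define
\[
\G^{(l)}(U)=\hocolim_{V\in\Op_l,\ V\subset U}\G(V),
\]
with the homotopy colimit taken in cdgas. We obtain a natural map $T_lF(U)\to\langle\G^{(l)}(U)\rangle$.

\begin{prop}\label{tower}
For every $l\geq 1$, the map $T_l\Kb_{n,j}\to\langle\G^{(l)}(\R^j)\rangle$ is a local model.
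\end{prop}

\begin{proof}
We prove the claim for every $U$ that is the interior of a domain obtained from a neighborhood of $\{|x|\geq 1\}$ by attaching finitely many handles.

First let $U\in\Op_l$ have $r$ balls. Then $T_lF(U)\simeq F(U)$ and $\G^{(l)}(U)\simeq\G(U)$. By isotopy invariance we may replace $U$ by a domain $K$ with $r$ closed balls. Evaluation at their centers gives $\E(K)\simeq C_r(\R^n)$, which is simply connected. By Proposition \ref{balls} and Theorem \ref{graphs}, the algebra $H^*(\G(\mathring K))$ is isomorphic to $H^*(C_r(\R^n))$, with generators $[\chi_{ab}]$ for $a\neq b$.

The form $I(\chi_{ab})$ is an average of the forms $G_\tau(\psi(x),\psi(x'))^*\mathrm{vol}$, with $x$ and $x'$ in the two balls. Contracting the balls and $\mathcal T$, we see that it represents $\omega_{ab}$. So $I$ is a quasi-isomorphism, and (c) applies.

In general we use the handle induction of \cite[Section 5]{Wei}. Order handle decompositions lexicographically by their numbers of handles, starting from the highest index. If there are only $0$-handles, and more than $l$ of them, let $A_0,\dots,A_l$ be $l+1$ of these. Otherwise let $A_0,\dots,A_l$ be parallel cocores in a handle of maximal index $q>0$. For $S\neq\emptyset$, the set $U\setminus\bigcup_{i\in S}A_i$ has a smaller decomposition. In the second case this is because one $q$-handle is replaced by $|S|-1$ handles of index $q-1$.

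By (W1), $T_lF(U)$ is the homotopy limit of the values of $T_lF$ on these sets, and $\G^{(l)}(U)$ is the corresponding homotopy colimit. The limit of a punctured cube is an iterated homotopy pullback. So the claim follows from the induction hypothesis and Lemma \ref{pullback}.
\end{proof}

\begin{lemma}\label{orders}
The map $Q\G^{(l)}(\R^j)\to Q\G(\R^j)\simeq HGC_{n,j}$ is a quasi-isomorphism in each order $k\leq l/2$.
\end{lemma}

\begin{proof}
The equivalence on the right follows from Proposition \ref{epsilon}. The order $k$ part of the Harrison complex is built by finitely many extensions from shifted direct summands of the tensor products $\G_{k_1}\otimes\dots\otimes\G_{k_p}$, with $k_i\geq1$ and $\sum k_i=k$. By Proposition \ref{poly}, it is a good functor of degree $\leq2k\leq l$. Since $Q$ commutes with homotopy colimits, the lemma is the dual of (W2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
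Concatenation makes $\Kb_{n,j}$ an H-space, so its fundamental group is abelian. Under (b), the map on homotopy groups induced by $\Kb_{n,j}\to\langle\G(\R^j)\rangle\simeq\langle S(HGC_{n,j})\rangle$ is $I_*$. By naturality and Proposition \ref{tower}, the map to the tower factors as
\begin{equation}\label{factor}
\pi_m(\Kb_{n,j})\otimes\R\xrightarrow{\ I_*\ }H^m(HGC_{n,j})^\vee\xrightarrow{\ r_l\ }H^m\bigl(Q\G^{(l)}(\R^j)\bigr)^\vee\cong\pi_m(T_l\Kb_{n,j})\otimes\R.
\end{equation}
The map $r_l$ is a product over the orders. By Lemma \ref{orders}, it is an isomorphism in orders $\leq l/2$. So the maps $r_l$ are jointly injective, which proves (2).

Let $n-j\geq3$ and fix $m$. By \eqref{degree}, only finitely many orders contribute to $H^m(HGC_{n,j})$. So $r_l$ is injective for large $l$. By (W3), the composite \eqref{factor} is bijective for large $l$. Hence $I_*$ is bijective.

By (W3) and Proposition \ref{tower}, the connected H-space $(\Kb_{n,j})_\iota$ has finite type. Its real cohomology is therefore freely generated by any graded subspace that pairs perfectly with its real homotopy groups. This gives the isomorphism of algebras. If $n\geq2j+2$, then $HGC_{n,j}$ lies in positive degrees by \eqref{degree}. Moreover $\Kb_{n,j}$ is connected, by (W3) with $l=1$, since $T_1\Kb_{n,j}$ is contractible. The last assertion of (1) follows.
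\end{proof}

\section{The top cohomology in codimension two}\label{top}

In this section $n=j+2$ and $j\geq2$.

\subsection{Periods of graph cocycles}

Let $c\in\G_k(\R^j)$ be a cocycle. We write
\[
c=\sum_{[\Gamma]}\frac{\alpha_\Gamma\otimes\Gamma}{|\mathrm{Aut}(\Gamma)|},
\]
where $\alpha_\Gamma$ is defined for every oriented graph and is equivariant under isomorphisms of graphs. With this normalization, the coefficient of $\Gamma$ in $Dc$ is $\pm d\alpha_\Gamma$ plus one term for each way of splitting a vertex of $\Gamma$.

A uni-trivalent graph $\Gamma$ has no splittings, so $\alpha_\Gamma$ is closed. For a cycle $Z$ in the configuration space of its black vertices, we define the \textit{period}
\[
W(Z,\Gamma)=\int_Z\alpha_\Gamma.
\]
If $Z$ is a point, this is the coefficient of $\Gamma$ in $\epsilon(c)$, normalized in the same way.

\begin{lemma}\label{stu}
\begin{itemize}
\item[(IHX)] For fixed $Z$, the function $W(Z,-)$ satisfies the IHX relation.
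\item[(STU)] Let the hair at $x$ end at a white vertex of $\Gamma$. Delete this hair and the white vertex, and end the two remaining half-edges at new black vertices $x',x''$. Call the result $\Gamma'$. Let $Z'$ be the cycle in which $x'$ takes the place of $x$, and $x''$ runs over a small sphere around $x'$. Then $W(Z,\Gamma)=\pm W(Z',\Gamma')$, with a sign that depends only on the conventions for orientations.
\end{itemize}
\end{lemma}

\begin{proof}
Integrate a coefficient of $Dc=0$ over $Z$; the exact term disappears. For (IHX), use a graph with one four-valent white vertex, which has three splittings. For (STU), use the graph in which the hair at $x$ has been contracted. Its bivalent black vertex has two splittings. They give $\alpha_\Gamma$ and $\partial_{\{x',x''\}}\alpha_{\Gamma'}$.
\end{proof}

\begin{notation}
Let $P_0,\dots,P_k$ be disjoint points and round $(j-1)$-spheres in $\mathring D^j$, where $P_0$ is a sphere. Let $\Gamma_0$ consist of $k$ chords $a_ib_i$. For $\rho\in\Sigma_k$, let
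\[
Z_\rho:(S^{j-1})^k\times P_1\times\dots\times P_k\longrightarrow C_{2k}(\R^j)
\]
be the following cycle. The point $b_i$ runs over $P_i$. The point $a_i$ is parametrized by the $i$-th factor $S^{j-1}$, and runs over a sphere concentric with $P_0$ and close to it. The radii increase in the order $a_{\rho(1)},\dots,a_{\rho(k)}$.

Define integers $\kappa_\rho$ by expanding the ordinary, ungraded commutator
\[
[\cdots[[t_1,t_2],t_3],\dots,t_k]=\sum_\rho\kappa_\rho\,t_{\rho(1)}\cdots t_{\rho(k)}.
\]
\end{notation}

\begin{lemma}\label{comb}
Suppose that $\epsilon(c)$ is a non-zero element of $H^{top}(HGC_{n,j}(g))$, with $g\geq1$. Then we can choose $P_0,\dots,P_k$, consisting of points and of $g$ concentric spheres including $P_0$, such that
\[
\sum_\rho\kappa_\rho W(Z_\rho,\Gamma_0)\neq0.
\]
\end{lemma}

\begin{proof}
We start with a point $Z$ and a connected $g$-loop graph $\Gamma$ such that $W(Z,\Gamma)\neq0$. Choose a black vertex $x$. Suppose that the white neighbor of $x$ does not lie on a cycle. Take a shortest path from $x$ to a cycle, and apply (IHX) to its last edge. In both new graphs $x$ is closer to a cycle, and one of them has a non-zero period. So we may assume that the neighbor of $x$ lies on a cycle.

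Now (STU) gives a connected graph with $g-1$ loops and a non-zero period. Repeat the procedure at $x'$. After $g$ steps we obtain a tree with $k+1$ leaves. It has a non-zero period on a product $P_0\times\dots\times P_k$ of points and $g$ concentric spheres.

Number the factors so that $P_0$ is a sphere. Modulo IHX, trees are spanned by the combs rooted at the leaf $P_0$. After renumbering $P_1,\dots,P_k$, we may thus assume that the tree is the comb $[\cdots[b_1,b_2],\dots,b_k]$.

Apply (STU) at the root. Let $x''=a_k$ be the end of the new chord to $b_k$. A small sphere around $x'\in P_0$ is homologous to the difference of two spheres concentric with $P_0$, one slightly larger and one slightly smaller. The homology is the annulus between them with a small ball around $x'$ removed, and it exists uniformly over the cycle. So the period is, up to sign, the difference of two periods. In one of them $a_k$ lies outside $x'$, and in the other it lies inside.

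Repeat this at $x'$, within thinner and thinner annuli, and call the last root $a_1$. At each step all the cycles have the same parameter space, so the overall sign is the same in every term. The result is $\pm\sum_\rho\kappa_\rho W(Z_\rho,\Gamma_0)$.
\end{proof}

\subsection{The ribbon families}

Fix $P_0,\dots,P_k$ as in Lemma \ref{comb}. The spheres bound disjoint hemispheres in $\R^{j+1}\subset\R^n$. Choose disjoint ball neighborhoods in $\mathring D^n$ of these hemispheres and of the points. Join them by thickened arcs in the complement of $\R^j$. We obtain a box $D^{n-1}\times[0,1]\subset\mathring D^n$ that meets $\R^j$ in
\[
\bigsqcup_{i=0}^kL_i\times[0,1].
\]
Here $L_i\times[0,1]$ is a tubular neighborhood of $P_i$ in $\R^j$, and the $L_i$ lie in disjoint slabs of $D^{n-1}$. If $P_i$ is a point, $L_i$ is a properly embedded flat $(j-1)$-disk. If $P_i$ is a sphere, $L_i$ is a round $(j-1)$-sphere, which we may take as small as we like, and the height increases with the radius in $\R^j$.

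Let $V'$ be the convex set of vectors $v$ such that $L_0+v$ lies in the interior of $D^{n-1}$. Let $V\subset V'$ be the subset where $L_0+v$ misses all the other $L_i$. A smooth loop $\lambda$ in $V'$, based at $0$ and stationary near its ends, defines an immersion
\[
\psi_\lambda(x,t)=(x+\lambda(t),t)\quad\text{on }L_0\times[0,1],\qquad\psi_\lambda=\iota\quad\text{elsewhere}.
\]
This is an embedding if $\lambda$ lies in $V$. Since $V'$ is convex, we obtain a based map
\[
\Phi:\Omega V\longrightarrow\Kb_{n,j}.
\]

For $i\geq1$, put $d_i=0$ if $P_i$ is a point and $d_i=n-3$ if $P_i$ is a sphere. A meridian of the disk $L_i$, or a sphere enclosing the small sphere $L_i$, gives a based map $y_i:S^{d_i}\to\Omega V$. It extends to a map $D^{d_i+1}\to\Omega V'$ along which $L_0$ meets no $L_{i'}$ with $i'\neq 0,i$. When $d_i=0$, we also have the map $\bar y_i$ given by the reversed meridian.

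We call the $y_i$ and the $\bar y_i$ \textit{letters}. Concatenating the loops in a word of $p$ letters gives a map from a product of $p$ spheres to $\Omega V$, and hence a homology class. The fundamental class of $S^0$ is the difference of its two points. For $\rho\in\Sigma_k$, let
\[
f_\rho:S^{d_1}\times\dots\times S^{d_k}\longrightarrow\Omega V
\]
be the map of the word $y_{\rho(1)}\cdots y_{\rho(k)}$. Its factors are ordered by their labels, whatever $\rho$ is.

\subsection{Pairing the integrals with the families}\label{proofC}

\begin{prop}\label{pairing}
Let $c\in\G_{k'}(\R^j)$ be a cocycle, and let $f$ be a word of $p$ letters.
\begin{itemize}
\item[(1)] If $p>k'$, then $\langle I(c),\Phi_*[f]\rangle=0$.
\item[(2)] If $k'=k$ and $c$ has degree $\sum_i d_i$, then $\langle I(c),\Phi_*[f_\rho]\rangle=\pm W(Z_\rho,\Gamma_0)$. The sign does not depend on $\rho$.
\end{itemize}
\end{prop}

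\begin{proof}
We assume $p\geq k'$. Each letter occupies its own interval $J$ of heights. Filling in its parameter sphere by the disk $D^{d_i+1}$ creates double points between $L_0\times J$ and $L_i\times J$, and no others. The two preimages of the double points lie in the interiors of compact sets $N_a\subset L_0\times J$ and $N_b\subset L_i\times J$. We may take $N_a$ to be a tubular neighborhood of a sphere $P_a$, and $N_b$ a tubular neighborhood of a sphere or a point $P_b$. We call $a$ and $b$ the two ends of the letter.

Let $\mathbf A$ be the set of all $2p$ ends. The sets $N_a$ $(a\in\mathbf A)$ are disjoint, and we choose disjoint open tubular neighborhoods $\nu_a\supset N_a$. For $S\subset\mathbf A$, let $K_S=\R^j\setminus\bigcup_{a\in S}\mathring N_a$. Let $\Tot$ be the total complex of the cube $S\mapsto\G_{k'}(\mathring K_S)$. It contains $\G_{k'}(\R^j)$ as the subcomplex $S=\emptyset$.

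\medskip
\textit{Step 1: the pairing factors through $H^*(\Tot)$.}
For one letter with disk $D$ and ends $a,b$, assign the chains
\[
\partial D,\quad D,\quad D,\quad0\qquad\text{to}\qquad S=\emptyset,\quad\{a\},\quad\{b\},\quad\{a,b\}.
\]
With the usual signs, this is a cycle in the total complex of a square. Take the product over the letters. The immersions in the $S$-component are embeddings on $K_S$. So we obtain a cycle $\zeta$ in the total complex of the cube of chain complexes $C_*(\Embb(K_S))$, whose $\emptyset$-component represents $\Phi_*[f]$.

By Lemma \ref{model}, $\zeta$ lifts up to homology to the cube $C_*(\E(K_S))$. By Theorem \ref{stokes}, this lift pairs with $H^*(\Tot)$. Its value on $c$ is $\langle I(c),\Phi_*[f]\rangle$.

\medskip
\textit{Step 2: the cohomology of $\Tot$.}
Filter by the number $i\leq2k'$ of black vertices. In a graded piece we find the total complex of the cube $\Omega_c(C_i[\mathring K_S])$. By Mayer--Vietoris, it is quasi-isomorphic to the complex of germs of forms along the closed set of configurations that meet every $N_a$. This set is empty if $i<2p$. So $\Tot$ is acyclic if $p>k'$, which proves (1).

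Now let $p=k'=k$. Only $i=2k$ contributes, and the graphs are then the perfect matchings $\Gamma$ of $\mathbf A$. Thus
\[
H^*(\Tot)=\bigoplus_\Gamma H^*\Bigl(\prod_aP_a\Bigr)\otimes\Gamma,
\]
and the class of $c$ is given by the restrictions of the forms $\alpha_\Gamma$. In the situation of (2), these forms have degree
\[
\sum_id_i-k(n-1)+2kj=\sum_a\dim P_a.
\]
So $[c]=\sum_\Gamma W(Z_\rho,\Gamma)\,\vartheta\otimes\Gamma$, where $\vartheta$ is the generator of the top cohomology of $\prod_a P_a$.

\medskip
\textit{Step 3: the value on $\vartheta\otimes\Gamma$.}
Let $\Tot'\subset\Tot$ be the subcomplex spanned by the matchings whose coefficients have compact support in $\prod_a\nu_a$. The argument of Step 2 shows that this inclusion is a quasi-isomorphism.

The integrals on $\Tot'$ involve no white vertices and no boundary faces. So the deformation $\tau(y,r+t)$ gives a chain homotopy, natural in $S$, from $I$ to the integral formed with the ordinary Gauss map. The latter depends only on $\psi$, and we can evaluate it on $\zeta$ itself.

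In $\Tot'$, the class $\vartheta$ is Poincar\'e dual to the product of the relative cycles $(D_a,\partial D_a)$. Here $D_a\subset\nu_a$ is a normal disk of $P_a$ whose boundary lies outside $N_a$. For one letter, the pairing with $\zeta$ combines the three chains $\partial D\times D_a\times D_b$, $D\times\partial D_a\times D_b$ and $D\times D_a\times\partial D_b$ into the cycle $\partial(D\times D_a\times D_b)$. Hence the value on $\vartheta\otimes\Gamma$ is the integral of $\omega_\Gamma$ over the product, over all letters, of the cycles
\[
S^{n-1}\cong\partial(D\times D_a\times D_b)\longrightarrow C_2(D^{n-1}\times\mathring J).
\]

The balls $D^{n-1}\times\mathring J$ are disjoint. So an edge between ends of different letters carries an exact form, and only $\Gamma=\Gamma_0$ contributes. For $\Gamma_0$ we get the product of the degrees of the Gauss maps on these spheres. Each degree is the algebraic number of points of $D\times D_a\times D_b$ at which the two images coincide. This is the linking number of the meridian with $L_i$ if $L_i$ is a disk, and with a point of $L_i$ if $L_i$ is a sphere. It equals $\pm1$, and does not depend on the height of the letter. Since all the products are ordered by labels, the total sign does not depend on $\rho$.
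\end{proof}

\begin{proof}[Proof of Theorem \ref{Cthm}]
Let $k$ be the largest order that occurs in $w$. Let $c$ be the order $k$ part of $\sigma(w)$, and choose $P_0,\dots,P_k$ by Lemma \ref{comb}. Consider the iterated Samelson product
\[
\xi=\langle\cdots\langle\langle y_1,y_2\rangle,y_3\rangle,\dots,y_k\rangle\in\pi_*(\Omega V).
\]
Exactly $g-1$ of $P_1,\dots,P_k$ are spheres. So $\xi$ has degree $(g-1)(n-3)=(g-1)(j-1)$.

Let $h$ be the Hurewicz map to the Pontryagin ring, with $h(u)=u-1$ for $u\in\pi_0$. For $u,v\in\pi_0$ and $\eta,\eta'$ of positive degree, we have the standard formulas
\[
h\langle u,v\rangle=[hu,hv]\,u^{-1}v^{-1},\qquad h\langle u,\eta\rangle=\pm[hu,h\eta]\,u^{-1},\qquad h\langle\eta,\eta'\rangle=\pm[h\eta,h\eta'],
\]
with graded commutators on the right. If $u$ is a product of meridians and their inverses, then $u^{-1}-1$ is a linear combination of non-empty words. By induction, it follows that
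\[
h(\xi)=\pm\sum_\rho\kappa_\rho[f_\rho]+(\text{words of more than }k\text{ letters}).
\]
The Koszul signs of the graded commutators are absorbed here by our ordering of the factors of $f_\rho$.

By Proposition \ref{pairing}(1), neither the longer words nor the parts of $w$ of order less than $k$ contribute. By Proposition \ref{pairing}(2) and Lemma \ref{comb},
\[
\langle I(w),\Phi_*\xi\rangle=\pm\sum_\rho\kappa_\rho W(Z_\rho,\Gamma_0)\neq0.\qedhere
\]
\end{proof}

\subsection{A lower bound for the top cohomology}\label{lower}

For $g=2,3$ the next proposition is known; see \cite[Section 3]{Yos1}.

\begin{prop}\label{infinite}
For every $g\geq2$ and either parity of $n=j+2$, the space $H^{top}(HGC_{n,j}(g))$ is infinite-dimensional.
\end{prop}

\begin{proof}
A top cocycle is a function on oriented connected uni-trivalent graphs that satisfies IHX. For odd $n$, an orientation is equivalent to a choice of cyclic orders at the trivalent vertices. For even $n$, it is equivalent to such a choice together with an orientation of $H_1(\Gamma;\R)$; see \cite{CV}.

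Consider all choices of cyclic orders on $\Gamma$ that thicken it to a planar surface, together with all numberings $0,\dots,g$ of the boundary circles. Such a structure orients $\Gamma$, since the circles $1,\dots,g$ form a basis of $H_1$. Put
\[
w(\Gamma)=\sum\pm X_0^{s_0}\cdots X_g^{s_g}.
\]
The sum is over these structures, $s_i$ is the number of hairs on the $i$-th circle, and the sign compares the two orientations.

As in \cite{Bar}, $w$ satisfies IHX. Indeed, a cyclic order at a four-valent vertex has two planar splittings. They give the same numbered surface and occur with opposite signs. So each coefficient of $w$ is a top cocycle.

Take the theta graph if $g=2$, the tetrahedron if $g=3$, and the prism over a $(g-1)$-gon if $g\geq4$. This graph has exactly two planar structures, which are mirror images; for $g\geq3$ this is Whitney's theorem. Attach $m_e$ hairs to each edge $e$, with $s=\sum m_e$ hairs in total. Let $l(e)$ and $r(e)$ be the faces on the two sides of $e$. Summing over the sides of the hairs gives
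\[
p=\prod_e(X_{l(e)}-X_{r(e)})^{m_e}.
\]
Taking the mirror image exchanges the two sides and reverses the boundary circles. Therefore
\[
w(\Gamma)=\pm\bigl(1+(-1)^{s+g(n+1)}\bigr)\sum_{\pi\in\Sigma_{g+1}}\mathrm{sgn}(\pi)^{n+1}\,\pi\cdot p.
\]

The dual graph is connected, so the polynomials $p$ span all polynomials of degree $s$ in the differences $X_i-X_{i'}$. Since $g+1\geq3$, these include non-zero symmetric polynomials and non-zero alternating polynomials for every large $s$. For example, take monomials in the second and third power sums of the centered variables, multiplied by the Vandermonde determinant in the alternating case. So there is a non-zero top cocycle with $s$ hairs for every large $s\equiv g(n+1)\pmod2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
By Theorem \ref{Cthm}, $H^{top}(HGC_{j+2,j}(g))$ injects into $\mathrm{Hom}(\pi_{(g-1)(j-1)}\Kb_{j+2,j},\R)$. By Proposition \ref{infinite}, this homotopy group has infinite rank. The space of long immersions is $\Omega^j\Inj$, whose homotopy groups are finitely generated. So the same conclusion holds for $\K_{j+2,j}$.

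For the last claim we use, as in \cite{BG}, the fiber sequence
\[
\mathrm{Diff}_\partial(S^1\times D^3)\longrightarrow\mathrm{Diff}_\partial(D^4)\longrightarrow\K_{4,2}.
\]
Normal framings can be ignored here because $\Omega^2SO(2)$ is contractible. The second map is null-homotopic, since diffeomorphisms of $D^4$ can be shrunk into a ball disjoint from $D^2$. Hence $\pi_m\K_{4,2}$ injects into $\pi_{m-1}\mathrm{Diff}_\partial(S^1\times D^3)$.
\end{proof}

\begin{thebibliography}{Yos3}
\bibitem[AT]{AT} G. Arone and V. Turchin, \textit{Graph-complexes computing the rational homotopy of high dimensional analogues of spaces of long knots}, Ann. Inst. Fourier 65 (2015).
\bibitem[Bar]{Bar} D. Bar-Natan, \textit{On the Vassiliev knot invariants}, Topology 34 (1995).
\bibitem[Ber]{Ber} A. Berglund, \textit{Rational homotopy theory of mapping spaces via Lie theory for $L_\infty$-algebras}, Homology Homotopy Appl. 17 (2015).
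\bibitem[BG]{BG} R. Budney and D. Gabai, \textit{Knotted 3-balls in $S^4$}, arXiv:1912.09029.
\bibitem[BT]{BT} R. Bott and C. Taubes, \textit{On the self-linking of knots}, J. Math. Phys. 35 (1994).
\bibitem[CCL]{CCL} A. Cattaneo, P. Cotta-Ramusino and R. Longoni, \textit{Configuration spaces and Vassiliev classes in any dimension}, Algebr. Geom. Topol. 2 (2002).
\bibitem[CR]{CR} A. Cattaneo and C. Rossi, \textit{Wilson surfaces and higher dimensional knot invariants}, Comm. Math. Phys. 256 (2005).
\bibitem[CV]{CV} J. Conant and K. Vogtmann, \textit{On a theorem of Kontsevich}, Algebr. Geom. Topol. 3 (2003).
\bibitem[FTW]{FTW} B. Fresse, V. Turchin and T. Willwacher, \textit{The rational homotopy of mapping spaces of $E_n$ operads}, arXiv:1703.06123.
\bibitem[GK]{GK} T. Goodwillie and J. Klein, \textit{Multiple disjunction for spaces of smooth embeddings}, J. Topol. 8 (2015).
\bibitem[GW]{GW} T. Goodwillie and M. Weiss, \textit{Embeddings from the point of view of immersion theory II}, Geom. Topol. 3 (1999).
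\bibitem[Iri]{Iri} D. Irikura, \textit{Infinite-dimensionality of the rational homotopy groups of the space of long embeddings of codimension 2}, arXiv:2606.01903.
\bibitem[Kon1]{Kon1} M. Kontsevich, \textit{Feynman diagrams and low-dimensional topology}, First European Congress of Mathematics II, Birkh\"auser, 1994.
\bibitem[Kon2]{Kon2} M. Kontsevich, \textit{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. 66 (2003).
\bibitem[Kos]{Kos} D. Kosanovi\'c, \textit{Embedding calculus and grope cobordism of knots}, Adv. Math. 451 (2024).
\bibitem[Let]{Let} D. Leturcq, \textit{Generalized Bott--Cattaneo--Rossi invariants of high-dimensional long knots}, arXiv:1907.01712.
\bibitem[LM]{LM} J. Lobo Fernandes and S. Mu\~noz-Ech\'aniz, \textit{Diffeomorphism groups of solid tori and the rational pseudoisotopy stable range}, arXiv:2602.08140.
\bibitem[LV]{LV} P. Lambrechts and I. Voli\'c, \textit{Formality of the little $N$-disks operad}, Mem. Amer. Math. Soc. 230 (2014).
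\bibitem[MP]{MP} J. P. May and K. Ponto, \textit{More concise algebraic topology}, University of Chicago Press, 2012.
\bibitem[Sak]{Sak} K. Sakai, \textit{Configuration space integrals for embedding spaces and the Haefliger invariant}, J. Knot Theory Ramifications 19 (2010).
\bibitem[Sul]{Sul} D. Sullivan, \textit{Infinitesimal computations in topology}, Publ. Math. IH\'ES 47 (1977).
\bibitem[SW]{SW} K. Sakai and T. Watanabe, \textit{1-loop graphs and configuration space integral for embedding spaces}, Math. Proc. Cambridge Philos. Soc. 152 (2012).
\bibitem[TW]{TW} V. Turchin and T. Willwacher, \textit{Relative (non-)formality of the little cubes operads and the algebraic Cerf lemma}, Amer. J. Math. 140 (2018).
\bibitem[Vol1]{Vol1} I. Voli\'c, \textit{Configuration space integrals and Taylor towers for spaces of knots}, arXiv:math/0401282.
\bibitem[Vol2]{Vol2} I. Voli\'c, \textit{Configuration space integrals and the topology of knot and link spaces}, arXiv:1310.7224.
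\bibitem[Wat]{Wat} T. Watanabe, \textit{Theta-graph and diffeomorphisms of some 4-manifolds}, arXiv:2005.09545.
\bibitem[Wei]{Wei} M. Weiss, \textit{Embeddings from the point of view of immersion theory I}, Geom. Topol. 3 (1999).
\bibitem[Yos1]{Yos1} L. Yoshioka, \textit{On hidden face contributions of configuration space integrals for long embeddings}, arXiv:2410.13168.
\bibitem[Yos2]{Yos2} L. Yoshioka, \textit{Cocycles of the space of long embeddings and BCR graphs with more than one loop}, arXiv:2212.01573.
\bibitem[Yos3]{Yos3} L. Yoshioka, \textit{Some non-trivial cycles of the space of long embeddings detected by configuration space integral invariants using $g$-loop $(g=2,3)$ graphs}, arXiv:2502.12547.
\end{thebibliography}

\end{document}
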